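\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ov}{Ov}

\begin{document}
\title{Sharp noise sensitivity in Gaussian last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider last passage percolation on $\Z^{1+d}$, $d\ge1$, with Gaussian weights, and resample each weight with probability $t$. Let $T_n$ be the passage time over distance $n$ along the time axis. We prove that $T_n$ decorrelates when $t\gg\Var(T_n)/n$, at a polynomial rate, and that the geodesic keeps almost all of its vertices when $t\ll\Var(T_n)/n$. This establishes, for a non-solvable lattice model in every dimension, the sharp transition conjectured by Ahlberg, Deijfen and Sfragara for first passage percolation. Its decorrelation part was also predicted by Nguyen for the chemical distance. No assumption on the limit shape or on exponents is made.
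\end{abstract}
\maketitle

\section{Introduction}
\subsection{Model and main result}
\emph{Last passage percolation} describes the ground state of a directed polymer in a random medium. Fix $d\ge1$. The \emph{vertices} are the points $(s,x)\in\Z\times\Z^d$ with $s+x_1+\dots+x_d$ even. They carry independent standard Gaussian weights $\omega_v$. At each step, a \emph{path} increases the time $s$ by one and moves $x$ to a nearest neighbour. Its weight $\omega(\gamma)$ is the sum of the weights of its vertices, the first one excluded.

For even $n\ge2$, let $T_n$ be the largest weight of a path from $0$ to $(n,0)$. The maximizer $\pi$ is the \emph{geodesic}, regarded as a set of $n$ vertices. For $d=1$ this is the corner growth model in the diagonal direction. A change of sign turns the model into directed first passage percolation. No exact solution is known in any dimension.

For $t\in[0,1]$, replace each weight by an independent copy with probability $t$, and write $T_n^t$ and $\pi^t$ for the new passage time and geodesic. Put
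\[
\hat t_n:=\Var(T_n)/n .
\]
Chatterjee \cite{Cha} proved that superconcentration ($\hat t_n\to0$) is equivalent to chaos of the geodesic, with this model as a principal example. Ahlberg, Deijfen and Sfragara \cite{ADS1,ADS2} extended the principle to first and last passage percolation with general weights, and Nguyen \cite{Ngu} to the chemical distance in Bernoulli percolation.

These works show that the \emph{passage time} is stable for $t\ll\hat t_n$ and that the \emph{geodesic} is chaotic for $t\gg\hat t_n$. They do not locate the transition of either object. The two missing statements are stability of the geodesic below $\hat t_n$ and decorrelation of the passage time above $\hat t_n$. For first passage percolation they are Conjectures 4 and 5 of \cite{ADS1}. The second is also the question left open in \cite[Section 1.1]{Ngu}.

Progress has mostly come from solvable models. In Brownian last passage percolation, Ganguly and Hammond \cite{GH} located the transition of the geodesic up to a subpolynomial factor. Bhatia \cite{Bha} removed that factor, and lists decorrelation above the critical scale as open. In geometric last passage percolation, Ahlberg, Hillairet and Toropova \cite{AHT} proved noise sensitivity in the sense of \cite{BKS}, for $t\gg1/\log n$. See \cite{AR} for restricted crossing times in first passage percolation. We prove both missing statements for the Gaussian lattice model.

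\begin{theorem}\label{main}
Let $d\ge1$. There are $c,C>0$ such that the following hold for all even $n$ and $t\in(0,1]$.
\begin{itemize}
\item[(i)] (Stable regime) We have $\Corr(T_n,T_n^t)\ge1-t/\hat t_n$. For every $\eta>0$ there is $\eps=\eps(\eta,d)>0$ such that
\[
\E|\pi\cap\pi^t|\ge(1-\eta)n\qquad\text{whenever }t\le\eps\hat t_n .
\]
\item[(ii)] (Sensitive regime) We have
\[
0\le\Corr(T_n,T_n^t)\le C(\hat t_n/t)^c,\qquad \E|\pi\cap\pi^t|\le C(\hat t_n/t)^c\,n .
\]
\end{itemize}
Moreover $cn^{-1+c}\le\hat t_n\le Cn^{-c}$.
\end{theorem}

Thus the energy and the ground state lose their memory at the same noise level, and this level is polynomially small. The theorem is an analogue for a growth model of the sharp noise sensitivity of critical planar percolation \cite{GPS}.

\begin{remark}
We use that the passage time is a convex function of Gaussian variables, and that the model is symmetric about the time axis. We do not prove the conjectures for undirected first passage percolation or for the chemical distance, and we do not determine the order of $\Var(T_n)$.
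\end{remark}

\subsection{Sketch of the proofs}
We work with the Ornstein--Uhlenbeck perturbation $e^{-t}\omega+\sqrt{1-e^{-2t}}\,\tilde\omega$, where $\tilde\omega$ is an independent copy of $\omega$. Let $\Gamma(t)$ be the covariance of the two passage times and $\Ov(t)$ the expected overlap of the two geodesics. Then $\Ov$ is non-increasing and
\begin{equation}\label{covf}
\Gamma'(t)=-e^{-t}\Ov(t);
\end{equation}
see \cite{Cha}. Our aim is the following.

\begin{theorem}\label{OU}
\emph{(a)} For every $\eta>0$ there is $\eps>0$ such that $\Ov(\eps\hat t_n)\ge(1-\eta)n$ for all even $n$.

\emph{(b)} $\Gamma(t)\le C(\hat t_n/t)^c\Var(T_n)$ for $t\in(0,1]$.
\end{theorem}

To each length $m$ we attach a fluctuation scale $\sigma(m)$ and a transversal scale $w(m)$, with $\Var(T_n)\asymp\sigma(n)^2$. The proof then has three steps.

\smallskip\noindent\textbf{Step 1: Regularity of near-geodesics.}
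We show that $w(m)/m$, $\sigma(m)/w(m)$ and $\sigma(m)^2/m$ all decay polynomially. The first two facts replace the usual curvature assumption. They imply that a near-geodesic which is regular at one scale is more regular at the next smaller scale, unless a rare \emph{local} event occurs.

\smallskip\noindent\textbf{Step 2: Stability of the geodesic.}
By the Ehrhard and BK inequalities, resampling a time window of length $m$ has a uniformly positive chance of opening a gap $\sigma(m)$ between the geodesic and every path disjoint from it there. Using many scales, small gaps are rare enough to be summed over all excursion lengths. This gives (a).

\smallskip\noindent\textbf{Step 3: Decorrelation.}
Given $t$, choose $m$ with $\sigma(m)^2/m\asymp t$. Let $N$ count the boxes of scale $m$ visited by near-geodesics of both environments. A block Efron--Stein inequality gives $\Gamma(t)\lesssim\sigma(m)^2\E N$. By Step 2, a Cameron--Martin shift of bounded cost forces the two geodesics to share order $m$ vertices in such a box, so $\Ov(t)\gtrsim m\E N$. Up to terms from larger scales, this says that
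\[
\Gamma(t)\lesssim-t\,\Gamma'(t),
\]
which forces polynomial decay whatever the exponents are.

\smallskip
Several ideas come from earlier work. Record scales are taken from Basu, Sidoravicius and Sly \cite{BSS1}, and our bound on mean passage times follows the skeleton method of Alexander \cite{Ale}. Ehrhard's inequality is used as in \cite{PV,Val}. Local modifications along geodesics go back to \cite{BK93}. The decomposition into excursions in Step 2 follows \cite{GH,Bha}, and differential inequalities in the noise parameter appear in \cite{TV}.

Polynomial decay of $\Var(T_n)/n$ is known for rotationally invariant models \cite{BSS2,AB}. The other two decay statements of Step 1 are finite-scale relatives of strict convexity and differentiability of the limit shape. Recent planar results on the latter properties are in \cite{OAI,JRS}; we do not use them.

\subsection{Proof of Theorem \ref{main} via Theorem \ref{OU}}
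Expand $T_n=\sum a_\alpha H_\alpha$ in orthonormal Hermite polynomials, and give each $\alpha\ne0$ the probability $a_\alpha^2/\Var(T_n)$. Write $|\alpha|=\sum_v\alpha_v$, and let $s(\alpha)$ be the size of the support of $\alpha$. Since $\partial_vT_n=\one_{v\in\pi}$, we have $\E|\alpha|=1/\hat t_n$ and
\[
\Corr(T_n,T_n^t)=\E(1-t)^{s(\alpha)},\qquad
\E|\pi\cap\pi^t|=\sum_{v,\alpha}\alpha_va_\alpha^2(1-t)^{s(\alpha-\delta_v)} .
\]
As $s(\alpha)\le|\alpha|$, the first quantity is at least $1-t/\hat t_n$ and the second is at least $\Ov(-\log(1-t))$. This proves (i).

We have $\Gamma(t)=\Var(T_n)\E e^{-t|\alpha|}$, so Theorem \ref{OU}(b) gives $\pr(|\alpha|\le x/\hat t_n)\le Cx^c$. It remains to compare $|\alpha|$ with $s(\alpha)$. Given the other weights, $\one_{v\in\pi}$ has the form $\one_{\omega_v>y}$. Its squared norm in Hermite degrees at least $k$ is at most $Ck^{-1/2}e^{-y^2/2}$, by the noise sensitivity bound for a half-line \cite{Led}. This is a constant times $k^{-1/2}\E[\omega_v\one_{\omega_v>y}]$. Summing over $v$ and using $\E T_n\le Cn$, we find that $b_k(\alpha):=\sum_v\alpha_v\one_{\alpha_v>k}$ satisfies
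\[
\E b_k(\alpha)\le Ck^{-1/2}/\hat t_n,\qquad |\alpha|\le k\,s(\alpha)+b_k(\alpha).
\]
Let $\rho=t/\hat t_n\ge1$, $k=\lceil\rho^{1/2}\rceil$ and $x=\rho^{-1/8}$. Outside probability $Cx^c+Ck^{-1/2}/x$ we have $t\,s(\alpha)\ge\rho x/(2k)$. This bounds the correlation. Since $s(1-t)^{s-1}\le1/t$, the overlap is at most $\Var(T_n)(k/t+\E b_k)\le C\rho^{-1/4}n$. The bounds on $\hat t_n$ follow from \eqref{var}, (S1) and Proposition \ref{saving} below. \qed

\subsection{Structure of the paper and some notation}
Section \ref{s2} collects the ingredients. Sections \ref{s3}, \ref{s4} and \ref{s5} carry out the three steps. The appendices construct $\sigma$ and $w$.
\begin{itemize}
\item \emph{Centring.} Let $\mu=\lim\E T_n/n=\sup\E T_n/n$ and $Y(\gamma)=\omega(\gamma)-\mu|\gamma|$, where $|\gamma|$ is the duration. The \emph{cost} of $\gamma$ is $-Y(\gamma)$. Two vertices $u,v$ are \emph{joinable} if some path goes from $u$ to $v$. Let $Y(u,v)$ be the maximum of $Y$ over these paths, and $Y_n=T_n-\mu n$.
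\item \emph{Mean cost.} The function $h(v)=-\E Y(0,v)$ is subadditive. By reflection, $2h(t,z)\ge h(2t,0)\ge0$.
\item \emph{Excess and oscillation.} A path from $0$ to $(n,0)$ has \emph{excess} $Y_n-Y(\gamma)$. Spatial distances are in the supremum norm, and $\osc(\gamma)$ is the largest spatial distance from a vertex of $\gamma$ to its start.
\item \emph{Windows and cells.} A \emph{window} is a time interval $W=(s,s']$. We write $\gamma|_W$ for the part of $\gamma$ from time $s$ to time $s'$. Its weight uses only vertices with times in $W$. \emph{Cells} are the cubes of a regular partition of $\Z^d$.
\item \emph{Constants.} Unless stated otherwise, $c$, $C$ and the constants in $\lesssim$, $\asymp$ depend only on $d$ and on parameters already fixed. We write $\zeta$ for a standard Gaussian and $\bar\Phi(g)=\pr(\zeta>g)$.
\end{itemize}

\section{Ingredients for the proof}\label{s2}
\subsection{Convexity and disjoint occurrence}
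Let $f=\max_\alpha(a_\alpha+\sum_{v\in\alpha}\omega_v)$, over a finite family of nonempty vertex sets with constants $a_\alpha$. By Ehrhard's inequality \cite{Ehr}, $f$ has the law of $\psi(\zeta)$ for a \emph{convex} increasing function $\psi$; see \cite{Val}. In particular the median $\psi(0)$ is at most $\E f$.

We also use the BK inequality for product measures \cite{BK85,AGH}: the probability that several events occur on disjoint sets of coordinates is at most the product of their probabilities.

\begin{lemma}\label{ehr}
\emph{(i)} If $\pr(f>k\sigma)\le Ce^{-ck}$ for all $k\ge1$, then
\[
|\psi(x)-\E f|\lesssim\sigma(1+x^2)+\sqrt{\sigma|\E f|}\,(1+|x|).
\]
\emph{(ii)} Suppose $\pr(f\ge\psi(0)+u)\ge p$, with $u>0$ and $0<p\le1/10$. There is $y$ with $\pr(f\ge y)\le1/100$ such that the following event has probability at least $p^C$: we have $f\ge y+u$, and no two disjoint sets $\alpha$ both have value at least $y$.
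\end{lemma}
\begin{proof}
(i) We have $|\psi(0)|\lesssim|\E f|+\sigma$, and $\psi(G)\lesssim\sigma G^2$ for $G\ge1$. By convexity, $|\psi(x)-\psi(0)|\le(|x|/G)(\psi(G)-\psi(0))$ for $|x|\le G$. Take $G=1+|x|+\sqrt{|\E f|/\sigma}$. Integrating the result compares $\psi(0)$ with $\E f$.

(ii) Let $\bar\Phi(g)=p$ and $y=\psi(10g)$. Convexity gives $\psi(11g)\ge y+u$. By BK, the event has probability at least $\bar\Phi(11g)-\bar\Phi(10g)^2\ge p^C$.
\end{proof}

For the next lemma, fix $U>0$, cells of side $w$, and consecutive windows $W_1,\dots,W_N$. Let $Z(W,x)\ge0$ be the supremum of $Y+U\osc/w$ over paths that start in the cell $x$ and whose times lie in the closure of $W$. If $\gamma$ has pieces $\gamma_i=\gamma|_{W_i}$ starting in cells $x_i$, put
\[
\Xi(\gamma)=\sum_i\bigl(Z(W_i,x_i)-U\osc(\gamma_i)/(2w)\bigr).
\]

\begin{lemma}\label{concat}
We have
\[
Y(\gamma)+\frac{U\osc(\gamma)}{2w}\le\Xi(\gamma),\qquad
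\sum_i\Bigl(|Y(\gamma_i)|+\frac{U\osc(\gamma_i)}w\Bigr)\le6\,\Xi(\gamma)-5Y(\gamma).
\]
If $\E e^{\theta Z(W_i,x)}\le b$ for all $i,x$, then $\E\sup_\gamma e^{\theta\Xi(\gamma)}\le(Cb)^N$. Here the supremum is over paths with a given first cell, and $C$ depends only on $d$ and a lower bound for $\theta U$.
\end{lemma}
\begin{proof}
Write $Z_i=Z(W_i,x_i)$. From $Z_i\ge Y(\gamma_i)+U\osc(\gamma_i)/w$ we get the first inequality and also $\sum Z_i\le2\Xi-Y$. The left side of the second inequality is at most $3\sum Z_i-2Y$. For the last claim, sum over the sequences $(x_i)$, indexing cells by $\Z^d$. The windows are independent, and $\osc(\gamma_i)\ge(|x_{i+1}-x_i|-1)w$.
\end{proof}

\subsection{The natural scales}
Put $D=40d$. Given a function $w$, an \emph{$m$-box} is a set $[s,s+m]\times(x+[-w(m),w(m)]^d)$. An \emph{$m$-move} is a pair of vertices $u,v$ with $v-u=(t,z)$, $Dm\le t\le2Dm$ and $|z|\le w(m)$. Its cost is $-Y(u,v)$. The following is proved in the appendices.

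\begin{proposition}\label{scales}
There are non-decreasing $\sigma,w:[1,\infty)\to[1,\infty)$, with $w$ taking even integer values, such that:
\begin{itemize}
\item[(S1)] For $m\le M$,
\[
(M/m)^c\lesssim\frac{\sigma(M)}{\sigma(m)}\lesssim(M/m)^{1/2},\qquad
\frac{\sigma(M)}{\sigma(m)}\lesssim\frac{w(M)}{w(m)}\lesssim\frac Mm .
\]
\item[(S2)] Outside probability $Ce^{-ck}$, every path of duration at most $2m$ that starts in a given $m$-box satisfies $Y+\sigma(m)\osc/w(m)\le k\sigma(m)$.
\item[(S3)] Outside probability $Ce^{-ck}$, every $m$-move from a given $m$-box costs at most $k\sigma(m)$.
\item[(S4)] There are $K_0$ and $c_k>0$ such that, for all $k$ and even $t\ge2$, with probability at least $c_k$ some path from $0$ to $(t,0)$ has $Y\ge k\sigma(t)$ and $\osc\le K_0w(t)$.
\end{itemize}
\end{proposition}

Since $\E Y_n\le0$, properties (S2)--(S4) give
\begin{equation}\label{var}
\E Y_n^2\asymp\Var(T_n)\asymp\sigma(n)^2 .
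\end{equation}
The \emph{$m$-net} is $2\lfloor m\rfloor\Z\times w(m)\Z^d$. To \emph{bracket} a path at scale $m$ is to prolong it at both ends by $m$-moves, so that its endpoints lie in the $m$-net.

To \emph{plant} an increasing event of probability $p$ that depends on a region $\cR$ is to couple $\omega$ with a field $\omega^+\ge\omega$, equal to $\omega$ off $\cR$, whose law is conditioned on that event. The Harris inequality and Strassen's theorem provide this coupling. The law of $\omega^+$ has density at most $1/p$.

\subsection{An estimate for lattice animals}
The next bound is of the type proved in \cite{CGGK}.

\begin{lemma}\label{animal}
Split $(0,n]$ into $N$ windows with lengths in $[m/2,2m]$. Let $x_W$ be the cell of side $w(m)$ in which $\pi|_W$ starts. Suppose that each event $\mathcal E(W,x)$ has probability at most $p$ and depends only on independent variables attached to $W$, including its weights. Then
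\[
\frac1N\sum_W\pr\bigl(\mathcal E(W,x_W)\bigr)\lesssim p^{1/(d+1)} .
\]
\end{lemma}
\begin{proof}
Call the left side $\eta$. By Lemma \ref{concat} and \eqref{var}, the sequence $(x_W)$ has expected total variation $O(N)$. Consider a nonempty sequence of pairs $(i_l,x_l)$ with increasing window indices, and put $(i_0,x_0)=(0,0)$. Give it the weight
\[
\prod_l c\,p^{-1}\eta^{d+1}e^{-\eta(i_l-i_{l-1}+|x_l-x_{l-1}|)}\one_{\mathcal E(W_{i_l},x_l)} .
\]
For small $c$, the sum $\Sigma$ of all these weights has mean at most $\eta N$. Hence $\E\log(1+\Sigma)\le\eta N$. Retaining only the sequence of occurrences along $\pi$ gives $\eta N\log(c\eta^{d+1}/p)\le C\eta N$.
\end{proof}

\section{Regularity of near-geodesics}\label{s3}
\subsection{Decay of the speed and of the slope}

\begin{lemma}\label{flat}
Fix an integer $r$ and $\eta>0$, and let $J$ be large. Let $Z:\{0,\dots,2^J\}\to\mathbb R^d$ be random, with $\E|Z(y+1)-Z(y)|\le a$ on average over $y$. There is $i\in[J/3,2J/3]$ with the following property. On a uniformly chosen dyadic interval of length $2^{i+r}$, with probability at least $1-\eta$, the values of $Z$ at multiples of $2^i$ are within $\eta a2^i$ of an affine function of slope at most $2a/\eta$.
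\end{lemma}
\begin{proof}
Let $V_i$ be the slope of $Z/a$ across the dyadic interval of length $2^i$ containing a uniform point. This is a reverse martingale with $\E|V_i|\le1$. Thus $\E(1+\|V_i\|_2^2)^{1/2}$ is bounded and non-increasing, and drops by $O(r/J)$ between some admissible $i$ and $i+r$. By strict convexity, $\E[|V_i-V_{i+r}|;|V_{i+r}|\le2/\eta]\to0$ uniformly as $J\to\infty$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{speed}
For $m\le M$ we have $w(M)/M\lesssim(m/M)^c\,w(m)/m$.
\end{lemma}
\begin{proof}
By iteration, it suffices to exclude that $w(n)/n\ge\eps s$, where $s=w(m_-)/m_-$, for a fixed $\eps$ and arbitrarily large $n/m_-$. We may take $n,m_-$ to be powers of two. By (S1), $\eps s\lesssim w(m)/m\lesssim s$ on $[m_-,n]$. Choose in turn a small $\delta$ and large powers of two $k$ and $b$.

By Lemma \ref{concat}, the increments of $\pi$ over time $m_-$ have average size $O(sm_-)$. Lemma \ref{flat} gives a scale $m$ such that, in nine tenths of the windows of length $km$ on average, $\pi$ is within $Csm/b$ of a line of slope $O(s)$ at all multiples of $m/b$. By Lemma \ref{concat}, its cost is at most $C\sigma(km)$ in nine tenths of these windows. By Lemma \ref{animal}, a path with both properties starts from a given cell of side $w(km)$ with probability at least $c_0$, where $c_0$ does not depend on $\delta,k,b$.

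Apply (S2) at the scales $km$ and $m/b$, with a union bound at the second. Outside probability $c_0/2$, every subpath of such a path costs $O(\sigma(km))$, and every subpath of duration at most $m/b$ has
\[
\osc\lesssim w(m/b)\,\sigma(km)/\sigma(m/b)\lesssim sm\sqrt{k/b}.
\]
For large $b$, the path therefore lies in one of $(Ck/\delta\eps)^{2d}$ fixed straight tubes of radius $\delta w(m)$.

Cut such a tube into $k$ pieces of duration $m$. Let $F_i$ be the maximum of $Y$ over crossings of the $i$th piece, and write $\sigma=\sigma(m)$. The $F_i$ are independent. If all their means are below $-\delta\sigma$, Lemma \ref{ehr}(i) and Chernoff's bound give $\pr(\sum F_i\ge-C\sqrt k\sigma)\le e^{-c(\delta)k}$ for large $k$. This cannot hold for every tube. So some piece has a maximum $F$ with $\E F\ge-\delta\sigma$.

This piece has order $1/\delta$ disjoint translates starting in one $m$-box. By (S2), $\pr(F>C\sigma)\le C\delta$. The function $\psi$ of $F$ thus satisfies $\psi(0)\ge-C\sigma$ and $\psi(G)\le C\sigma$, where $G\to\infty$ as $\delta\to0$. Convexity and the exponential upper tail give $\E|F-\psi(0)|=o(\sigma)$. Hence the negative part satisfies $\E F_-=o(\sigma)$.

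Join the ends of the piece to two fixed vertices by moves of scale $C\delta m$, which cost $o(\sigma)$. Then append a reflected copy. We obtain an even $t\asymp m$ with $\E(Y_t)_-=o(\sigma)$. But $\E(Y_t)_-\ge\E(Y_t)_+\gtrsim\sigma$ by (S4), a contradiction.
\end{proof}

In particular, vertices at time distance of order $m$ and spatial distance $O(w(m))$ are joinable when $m$ is large.

\begin{lemma}\label{connect}
There is $C_0$ such that the following holds outside probability $Ce^{-K^c}$. Any two joinable vertices in $[0,2m]\times[-4Kw(m),4Kw(m)]^d$, at time distance at least $m/K$, are joined by a path of cost at most $K^{C_0}\sigma(m)$ and oscillation at most $K^{C_0}w(m)/2$.
\end{lemma}
\begin{proof}
Let $m'=m/K^C$ with $C$ large. If $m'\ge1$, Lemma \ref{speed} allows us to join the vertices by $m'$-moves along a line. Apply (S3) and (S2) to the polynomially many in $K$ boxes involved. If $m'<1$, only polynomially many vertices matter, and all their weights are likely to exceed $-K$.
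\end{proof}

\begin{lemma}\label{slope}
For $m\le M$ we have $\sigma(M)/w(M)\lesssim(m/M)^c\,\sigma(m)/w(m)$.
\end{lemma}
\begin{proof}
As before, suppose that $\eps a\lesssim\sigma/w\lesssim a$ on $[m_-,M]$, with $M/m_-$ arbitrarily large. Let $n$ be uniform among the even integers in $[3DM,4DM]$. Put $Z_n(y)=Y(0,(n,ye_1))$ for even $y\in[0,w(M)]$.

For even $t\le DM$, the difference $Z_n(y)-Z_{n-t}(y)$ is bounded below by a copy of $Y_t$. Its mean telescopes in $n$, and is $O(\sigma(M)t/M)=O(\sigma(t))$. Therefore
\begin{equation}\label{tel}
\E|Z_n(y)-Z_{n-t}(y)|\lesssim\sigma(t).
\end{equation}
Repeat this with an $m_-$-move of displacement $w(m_-)$, telescoping also in $y$. This gives $\E|Z_n(y+w(m_-))-Z_n(y)|\lesssim aw(m_-)$ on average over multiples $y$ of $w(m_-)$.

Fix a large integer $R$ and then a small $\eta$. Lemma \ref{flat} gives an even $t$ with $m_-\ll t\ll M$ and a spacing $u\asymp w(t)$ with the following property. For a uniform multiple $y$ of $u$, with probability at least $1-\eta$, the five numbers $z_j=Z_n(y+jRu)$, $|j|\le2$, are within $\sigma/10$ of an affine function of $j$. Here $\sigma=\sigma(t)$.

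Let $\cR=[n-2t,n-t]\times\{|x-ye_1|\le K_0w(t)\}$. By \eqref{tel}, Lemma \ref{connect} and (S2), there is $A$, independent of $R$ and $\eta$, such that with probability at least $1/2$:
\begin{itemize}
\item $z_0\le Z_{n-2t}(y)+A\sigma$;
\item every vertex of $\cR$ is joined to $(n,ye_1)$ at cost at most $A\sigma$;
\item every path from $\cR$ of duration at most $2t$ has $Y\le A\sigma-\sigma\osc/w(t)$.
\end{itemize}
Plant a path in $\cR$ from $(n-2t,ye_1)$ to $(n-t,ye_1)$ with $Y\ge(2A+1)\sigma$. Then $z_0^+\ge z_0+\sigma$. For small $\eta$, with positive probability the above events hold and both $(z_j)$ and $(z_j^+)$ are nearly affine.

Suppose that the $\omega^+$-geodesic defining $z_j^+$, $j\ne0$, meets $\cR$. Considering its last vertex in $\cR$ gives $z_j^+\le z_0^+-\sigma$ for large $R$. By near-affinity this cannot happen for both signs of $j$. So, say, $z_j^+=z_j$ for $j=1,2$. Extrapolation gives $|z_0^+-z_0|\le8\sigma/10$, a contradiction.
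\end{proof}

We can now estimate the mean cost in any direction. For $s>0$, let $m(s)$ be the least integer $m\ge1$ with $w(m)\le sm$. Put $\varphi(s)=\sigma(m(s))/m(s)$ and $\varphi(0)=0$. For $s\le2$ we have $w(m(s))\asymp s\,m(s)$. So (S1) and Lemmas \ref{speed} and \ref{slope} give
\begin{equation}\label{phi}
\lambda^{1+c}\lesssim\varphi(\lambda s)/\varphi(s)\lesssim\lambda^C\qquad(\lambda\ge1,\ \lambda s\le2).
\end{equation}
For every $(t,z)$ joinable from $0$, with $s=|z|/t$,
\begin{equation}\label{cost}
h(t,z)+\sigma(t)\asymp t\varphi(s)+\sigma(t).
\end{equation}
Indeed, Lemma \ref{concat} gives $h\ge\sigma(m)|z|/(2w(m))-C\sigma(m)t/m$ for $m\le t$. Take $m=m(s/C')$ with $C'$ large; if this exceeds $t$, then $t\varphi(s)\lesssim\sigma(t)$. For the upper bound, concatenate moves of scale $\min\{m(C's),t/D\}$ when $s$ is small and $t\ge D$. In the remaining cases use $h\le\mu t$.

\subsection{Good tiles}
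Fix a large integer $r$. For even $n$, the windows of \emph{generation} $i\ge0$ have endpoints $\lfloor kn/r^i\rfloor$, $0\le k\le r^i$. Put
\[
m_i=n/r^i,\qquad\sigma_i=\sigma(m_i),\qquad w_i=w(m_i).
\]
We use only generations for which $m_i$ exceeds a large constant.

A \emph{tile} $\tau$ of generation $i$ is the product of such a window $W$ and a cell of side $w_i$. Let $\tau^K$ consist of the vertices in $W$ within distance $K^{C_0}w_i$ of that cell, enlarging $C_0$ if needed. Let $\omega^\tau$ be obtained by replacing the weights in $\tau$ by those of an independent field $\omega^*$. A path is \emph{$K$-regular} in $W$ if $\osc(\gamma|_W)\le Kw_i$ and every subpath of $\gamma|_W$ has $|Y|\le K\sigma_i$.

We call $\tau$ \emph{$K$-good} if the following hold.
\begin{itemize}
\item[(G1)] Let $\gamma$ cross $W$, come within $w_i$ of $\tau$, and be $K$-regular in $W$. If its weight is within $\sigma_i$ of the best path in $\tau^K$ with the same endpoints, then $\gamma$ is $K/2$-regular in every child of $W$.
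\item[(G2)] In both $\omega$ and $\omega^\tau$, any two joinable vertices in the closure of $W$, within $3Kw_i$ of $\tau$ and at time distance at least $m_i/K$, are joined in $\tau^K$ at cost at most $K^{C_0}\sigma_i$.
\item[(G3)] If $i=0$, every path of excess at most $\sigma_0$ is $K$-regular in $(0,n]$.
\end{itemize}
For $i\ge1$, goodness depends only on the variables in $\tau^K$.

\begin{proposition}\label{good}
For every sufficiently large fixed $r$, a tile fails to be $K$-good with probability at most $Ce^{-K^c}$.
\end{proposition}
\begin{proof}
Property (G2) follows from Lemma \ref{connect}. For (G3), the lower tail of $Y_n$ and (S2) bound the oscillation. A union bound in (S2) then bounds $Y$ from above on all subpaths, and hence also from below.

For (G1), write $M=m_i$, $m=M/r$, $\sigma=\sigma(m)$, $w=w(m)$ and $m'=m/(40D)$. In this proof $c,C$ do not depend on $r$, and $o(K)$ denotes a quantity bounded by $C_rK^{9/10}\sigma$. Consider the vertices within $K^2w$ of $\tau$ and within time $M$ of $W$. Outside probability $C_re^{-K^c}$, the following hold there.
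\begin{enumerate}
\item The bounds (S2) at scales $m,M$ and (S3) at scale $m'$ hold with $k=\sqrt K$.
\item All joinable $u,v$ in the $m'$-net satisfy $|Y(u,v)+h(v-u)|\le K^{-1/4}h(v-u)+o(K)$.
\item Every joinable pair at time distance at most $2m$ is joined at cost at most $Cm+o(K)$ by a path within distance one of its bounding box.
\end{enumerate}
Item (2) is Lemma \ref{ehr}(i) with $|x|\le K^{1/10}$. Item (3) is a Gaussian union bound with one fixed path for each pair.

Let $\gamma$ be as in (G1). By (1), it suffices to show that it costs at most $K\sigma/4$ in every child. Suppose that it has cost $E_1>K\sigma/4$ in a child $I$. Let $r'=\lceil r^{1/4}\rceil$. On the longer side of $I$ there are at least $r/(3r')$ consecutive blocks of $r'$ children, not adjacent to $I$. Their total cost is at most $K\sigma(M)\le CK\sqrt r\sigma$. So one block $I'$ has cost at most $E_2:=Cr^{-1/4}E_1$.

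Let $z_1,z_2$ be the displacements of $\gamma$ across $I,I'$. Bracketing at scale $m'$, item (2), \eqref{phi} and \eqref{cost} give
\begin{equation}\label{two}
m\varphi(|z_1|/m)\le CE_1+o(K),\qquad r'm\,\varphi\bigl(|z_2|/(r'm)\bigr)\le CE_2+o(K).
\end{equation}
If $|z_2|>r'm/(4d)$, then $m\le CE_2+o(K)$. Near-optimality and (3) give $E_1\le Cm+o(K)$, which is impossible for large $r$ and $K$. Hence $|z_2|\le r'm/(4d)$.

We now transfer the displacement $z_1$ from $I$ to $I'$. Say that $I$ comes first; the other case is symmetric. Bracket the part of $\gamma$ between $I$ and $I'$. Translate its two net endpoints by a spatial net vector nearest to $-z_1$, and join them optimally. By (2), this loses only $o(K)$ compared with the original part.

The new path crosses the rest of $I$ with a bounded number of $m'$-moves, at cost $o(K)$. It crosses the rest of $I'$ with displacement $z_1+z_2+O(w)$, which is possible by the bound on $z_2$. By (2), \eqref{phi}, \eqref{cost} and \eqref{two}, this costs at most
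\[
C(r')^{-c}E_1+CE_2+o(K).
\]
By (1), the old cost in $I'$ was at least $-o(K)$, and the new path stays in $\tau^K$. It improves on $\gamma$ by at least $E_1/2-o(K)>\sigma(M)$, a contradiction.
\end{proof}

\subsection{Polynomial superconcentration}
Call a window $W$ of generation $i$ \emph{$K$-tame} if the following holds for each ancestor $W'$, of generation $i'\le i$: with $K'=K2^{i-i'}$, all tiles of $W'$ within $4K'w_{i'}$ of the start of $\pi|_{W'}$ are $K'$-good. By (G3) and (G1), $\pi$ is then $K$-regular in $W$. Proposition \ref{good} and Lemma \ref{animal} show that, on average over the windows of any generation,
\begin{equation}\label{tame}
\pr(W\text{ is not $K$-tame})\le Ce^{-K^c}.
\end{equation}

\begin{lemma}\label{unpred}
Fix $A$ and $\eps>0$, and let $i$ and $m_i$ be large. Let $s$ be the right end of a uniform window $W$ of generation $i$. If $x\in\Z^d$ is determined by $s$ and the weights up to time $s$, then $\pr(|\pi(s)-x|\le Aw_i)\le\eps$.
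\end{lemma}
\begin{proof}
Let $\mathcal B=\{s\}\times\{|y-x|\le Aw_i\}$, and let $X$ be the least excess of a path through $\mathcal B$. Suppose that $\pr(X=0)>\eps$. We show that
\begin{equation}\label{band}
\pr\bigl(\sigma(M)\le X\le C_\eps\sigma(M)\bigr)\ge c_\eps
\end{equation}
for $M=m_{i'}$ whenever $i-i'$ exceeds a constant. By (S1), this is impossible for large $i$.

Let $W'$ be the ancestor of $W$ of generation $i'$. Choose $K$ large, $K_1$ a large power of $K$, and then an even $m'$ with $M/m'$ close to a large constant. Write $\sigma'=\sigma(m')$ and $w'=w(m')$. We may assume $Aw_i\le w'$. Choose $x_0$ within one of $x+w(M)e_1$ so that $u_0=(s,x_0)$ is a vertex. Put $u_1=(s+2m',x_0)$ and
\[
\cR=[s+m',s+2m']\times\{|y-x_0|\le K_0w'\}.
\]
With probability at least $\eps/2$ all of the following hold:
\begin{itemize}
\item $X=0$, $W'$ is $K$-tame, and $s$ is at distance at least $2M/K$ from the ends of $W'$;
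\item paths from $\mathcal B$ of duration at most $2m'$ have $Y\le K\sigma'-\sigma'\osc/w'$;
\item $u_0$ is joined to every vertex of $\cR$ at cost at most $K_1\sigma'$.
\end{itemize}
For the last two items we used that $x$ is independent of the later weights. Connect to the ends of $\pi|_{W'}$ by (G2), and use $Y(0,v)+Y(v,(n,0))\le Y_n$. This gives
\[
Y(0,u_0)+Y(u_1,(n,0))\ge Y_n-K_1\sigma(M),\qquad
\max_{v\in\mathcal B}Y(0,v)\le Y(0,u_0)+K_1\sigma(M).
\]

Plant a path in $\cR$ from $(s+m',x_0)$ to $u_1$ with $Y\ge3K_1\sigma(M)$. This event has probability at least $c_\eps$. Then $Y_n^+\ge Y_n+\sigma(M)$, so paths avoiding $\cR$ have $\omega^+$-excess at least $\sigma(M)$. A path through $\mathcal B$ that meets $\cR$ can be rerouted through $u_0$ to its first vertex in $\cR$. This gains at least $\sigma'w(M)/(2w')-3K_1\sigma(M)$, which exceeds $\sigma(M)$ by Lemma \ref{slope}. Thus $X^+\ge\sigma(M)$.

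Finally, choose $K'$ so large that $W'$ is $K'$-tame for both $\omega$ and $\omega^+$, outside probability $\eps/4$. The $\omega^+$-geodesic meets $\cR$ and is $K'$-regular in $W'$. Replace its part in $W'$ using (G2) for $\omega$. This shows $X^+\le Y_n^+-Y_n\le C_\eps\sigma(M)$. The density bound for $\omega^+$ gives \eqref{band}.
\end{proof}

\begin{proposition}\label{saving}
There is $\beta\in(0,1)$ such that $\sigma(M)^2/M\lesssim(m/M)^\beta\sigma(m)^2/m$ for $m\le M$.
\end{proposition}
\begin{proof}
Put $\xi_\tau=(Y_n(\omega)-Y_n(\omega^\tau))_+$. Let $\mathcal F_W$ be generated by $\omega,\omega^*$ up to the end $s$ of $W$. Decompose the variance into martingale increments over the windows of generation $i$, and apply Efron--Stein to the tiles of each window:
\[
\Var(Y_n)\le\sum_W\sum_{\tau\text{ in }W}\E\bigl[\E[\xi_\tau\mid\mathcal F_W]^2\bigr].
\]
Let $\Lambda_W$ be the least power of two $K\ge4$ for which $W$ is $K$-tame. By (G2), $\xi_\tau\le\Lambda_W^C\sigma_i\one_{\pi\cap\tau\ne\emptyset}$, and $\pi$ meets $O(\Lambda_W^d)$ tiles of $W$.

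Split $\xi_\tau$ according to whether $\Lambda_W>A$. By \eqref{tame}, the first part contributes at most $Ce^{-A^c}r^i\sigma_i^2$. The second contributes at most
\[
A^C\sigma_i^2\sum_W\E\max_x\pr\bigl(|\pi(s)-x|\le3Aw_i\mid\mathcal F_W\bigr).
\]
By Lemma \ref{unpred} and \eqref{var}, there is a fixed $i$ such that $\sigma(r^im)^2\le\frac12r^i\sigma(m)^2$ for all large $m$. Iterate.
\end{proof}

\section{Stability of the geodesic}\label{s4}
For a set $I$ of times, let $\Delta(I)$ be the least $\delta$ such that two paths of excess at most $\delta$ are disjoint at all times in $I$. It is infinite if there are no two such disjoint paths.

\begin{lemma}\label{gap}
Let $I\subset(0,n]$ be a window of length $\ell$. If $C\le\ell'\le\ell$ and $R\ge\max\{n/\ell',C\}$, then
\[
\pr\bigl(\Delta(I)<\sigma(\ell')\bigr)\le C\exp\Bigl(-c\,\frac{\log(\ell/\ell')}{\log\log R}\Bigr)+\frac CR .
\]
\end{lemma}
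\begin{proof}
Let $K=(\log R)^{C_1}$ and $a=\lceil C_2\log K\rceil$, with $C_1$ and then $C_2$ large. Choose disjoint windows $W_1,\dots,W_J\subset I$ of generations $i_k=i_1+2a(k-1)$, with $m_{i_J+a}\ge\ell'$. We can take $J\ge c\log(\ell/\ell')/a-C$. Split $W_k$ into its $r^a$ \emph{subwindows} of generation $i_k+a$, and put $s_k=\sigma_{i_k+a}$. By (S1),
\begin{equation}\label{sep}
K\sigma_{i_k}\le r^as_k,\qquad 5K^{C_0}\sigma_{i_k}\le s_{k-1}.
\end{equation}

Let $\mathcal G$ be the event that the following hold within distance $4Kw_0$ of the axis. All tiles with $m_i\ge\ell'$ are $K$-good. Also, for each $k$, all crossings of $W_k$ have $\Xi\le Cr^as_k$ for the division into subwindows. Proposition \ref{good} and Lemma \ref{concat} give $\pr(\mathcal G^c)\le R^{-1}$. On $\mathcal G$, every path of excess at most $\sigma_{i_k}$ is $K$-regular in $W_k$.

Let $\mathcal O_k$ denote the weights outside $W_k$. We claim that
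\begin{equation}\label{open}
\pr(\Delta(W_k)\ge s_k\mid\mathcal O_k)\ge c\quad\text{whenever}\quad\pr(\mathcal G^c\mid\mathcal O_k)\le1/20,
\end{equation}
with $c$ independent of $R$.

Call a subwindow \emph{typical} if the piece of $\pi$ there has $|Y|\le As_k$ and $\osc\le Aw_{i_k+a}$. By Lemma \ref{concat} and \eqref{sep}, for a large constant $A$ at most one twentieth of the subwindows are atypical on $\mathcal G$. So some subwindow $W$ is atypical with probability at most $1/10$ given $\mathcal O_k$. Condition further on all weights outside $W$. With probability at least $4/5$, the conditional probability that $W$ is typical exceeds $1/2$.

In that case, some typical configuration has $Y_n$ at least its conditional median. Its geodesic enters and leaves $W$ at vertices $u,v$ with spatial distance at most $Aw_{i_k+a}$. Hence $Y_n$ exceeds the median by at least $s_k$ whenever $Y(u,v)\ge(A+1)s_k$. This has probability bounded below, by (S4) on the first half of $W$ and Lemma \ref{connect} on the second. Lemma \ref{ehr}(ii) now gives \eqref{open}.

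Let $E_k=\{\Delta(W_1\cup\dots\cup W_k)<s_k\}$, with $E_0$ the sure event. Obtain $\tilde\omega$ by resampling all of $W_k$. Suppose that $\omega\in E_k$ and that $\mathcal G$ holds for both fields.

By (G2), the two paths witnessing $E_k$ can be repaired inside $W_k$ for $\tilde\omega$, each losing at most $2K^{C_0}\sigma_{i_k}$. They stay disjoint in $W_1,\dots,W_{k-1}$. Repairing the $\tilde\omega$-geodesic for $\omega$ shows that $Y_n$ increases by at most the same amount. By \eqref{sep}, $\tilde\omega\in E_{k-1}$.

The two fields are independent given $\mathcal O_k$. Therefore, by \eqref{open},
\[
\pr(E_k)\le\E\bigl[\pr(E_k\mid\mathcal O_k)\pr(E_{k-1}\mid\mathcal O_k)\bigr]+2/R\le(1-c)\pr(E_{k-1})+C/R .
\]
The event in the statement is contained in $E_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{OU}(a)]
Let $t=\eps\hat t_n$. A \emph{bypass} of a path $\gamma$ is a path $b$ that meets $\gamma$ exactly at its two endpoints. Let $l(b)$ be its number of interior vertices, and $g(b)$ the weight lost by using $b$ in place of the corresponding part of $\gamma$. For a vertex $v$, let $\Psi_v$ be the truncation to $[0,1]$ of
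\[
\max_{\gamma\ni v}\ \min_b\ \frac{g(b)}{\sqrt{2t\,l(b)}} .
\]
Here $\gamma$ goes from $0$ to $(n,0)$, and $b$ ranges over its bypasses with an interior vertex at the time of $v$.

If $v\notin\pi$, then $\pi$ contains such a bypass for every $\gamma\ni v$, with $g(b)\le0$. So $\Psi_v=0$. Also $\|\nabla\Psi_v\|_2^2\le t^{-1}\one_{0<\Psi_v<1}$ almost everywhere. The mean square change of $\Psi_v$ in Ornstein--Uhlenbeck time $t$ is therefore at most $2\pr(0<\Psi_v<1)$. Hence
\begin{equation}\label{loss}
n-\Ov(t)\le3\sum_v\pr(v\in\pi,\ \Psi_v<1).
\end{equation}
On the event in \eqref{loss}, $\pi$ has a bypass over $v$ with $g(b)<\sqrt{2t\,l(b)}$.

Suppose first that $l(b)\le4n^{\beta/2}$. By Proposition \ref{saving}, avoiding $v$ loses at most $\delta=Cn^{-\beta/4}$. Given the other weights, this requires $y<\omega_v\le y+\delta$, where $y$ is the threshold for $v\in\pi$. That event has probability at most $C\delta\,\E[(1+\omega_v)\one_{\omega_v>y}]$. These bypasses contribute at most $C\delta(n+\E T_n)=o(n)$.

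Otherwise, choose a power of two $\ell\ge n^{\beta/2}$ with $2\ell\le l(b)<4\ell$. Then $\Delta(I)<\sqrt{8t\ell}$ for one of the two windows of length $\ell$ with an endpoint at the time of $v$. Put $\Theta=n/(\eps\ell)$ and $\ell'=\ell\,\Theta^{-\beta/8}$. For $n\ge1/\eps$ we have $\ell'\ge n^{\beta/4}$. For small $\eps$, Proposition \ref{saving} and (S1) give
\[
\sqrt{8t\ell}\le C\Theta^{-\beta/2}\sigma(\ell)\le\sigma(\ell').
\]
Apply Lemma \ref{gap} with $R=\Theta^2$. At each time, the probability of such a bypass is at most
\[
C\sum_\ell\bigl(e^{-c\log\Theta/\log\log\Theta}+\Theta^{-2}\bigr).
\]
The values of $\Theta$ form a geometric sequence bounded below by $1/\eps$, so this sum tends to zero with $\eps$. The claim follows for large $n$. Decreasing $\eps$ handles the finitely many remaining $n$.
\end{proof}

\section{Decorrelation of the passage time}\label{s5}
Let $g,\eta,\eta'$ be independent standard Gaussian fields, and put
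\[
\omega=e^{-t/2}g+\sqrt{1-e^{-t}}\,\eta,\qquad\omega'=e^{-t/2}g+\sqrt{1-e^{-t}}\,\eta' .
\]
These two \emph{replicas} have correlation $e^{-t}$. The fields used to resample tiles are built in the same way from an independent triple. The replicas are independent given $g$. So for all events $A,B$,
\begin{equation}\label{psd}
2\pr(\omega\in A,\omega'\in B)\le\pr(\omega,\omega'\in A)+\pr(\omega,\omega'\in B).
\end{equation}
By the Hermite expansion, $\pr(\omega,\omega'\in A)$ is non-increasing in $t$.

A tile of generation $i$ is \emph{shared} if, in each replica, some path of excess at most $\sigma_i$ meets it. For $i\ge1$, let $N_i(t)$ be the expected number of shared tiles. Put $N_i(t)=1$ for $i\le0$, and
\[
N_i^*(t)=\sum_{l\ge0}2^{-l}N_{i-l}(t).
\]

\subsection{Shared tiles are usually good}
Let $\tau$ have generation $i\ge1$. For $0\le j\le i$, let $\tau_j$ be the tile of generation $j$ containing a fixed vertex of $\tau$. Let $\Lambda(\tau)$ be the least power of two $k$, above a large constant, such that every $\tau_j$ is $k2^{i-j}$-good in both replicas. By (G3) and (G1), a path of excess at most $\sigma_i$ that meets $\tau$ is $\Lambda(\tau)2^{i-j}$-regular in the window of $\tau_j$.

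Being shared is a rare event. The next lemma shows that it does not strongly favour other rare events.

\begin{lemma}\label{key}
Let $j\le i$, and let $K\ge2^{i-j}$ exceed a large constant. For each tile $\tau$ of generation $i$, let $\mathcal B_\tau$ have probability at most $p$. If $j\ge1$, assume that it depends only on the variables in $\tau_j^{2K}$. Then, uniformly in $t$,
\[
\sum_\tau\pr\bigl(\tau\text{ shared},\ \Lambda(\tau)2^{i-j}\le2K,\ \mathcal B_\tau\bigr)\le pK^CN_i^*(t).
\]
\end{lemma}
\begin{proof}
Let $j'=j-\lceil C_3\log K\rceil$ with $C_3$ large, so that $i-j'=O(\log K)$. Suppose that $j'\le0$. Regularity in $(0,n]$ then confines $\tau$ to a fixed set of $K^C$ tiles. Also $N_i^*\ge2^{-i}\ge K^{-C}$, and the claim follows.

Now let $j'\ge1$. Condition on the variables outside $\cR=\tau_j^{2K}$. Let $\mathcal A$ be the event that the first two conditions have positive conditional probability. The summand is at most $p\,\pr(\mathcal A)$.

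On $\mathcal A$, fix one configuration inside $\cR$ that satisfies these conditions, and one witnessing path for each replica. Consider either replica. Let $y$ be the largest value of $Y$ on a path from $0$ to $(n,0)$ avoiding $\cR$; it is determined by the conditioning. The witness is $2K$-regular in the window of $\tau_j$. So its part outside that window has value at least $y-3K\sigma_j$.

Sample the variables inside $\cR$ afresh. With probability at least $1/2$, (G2) holds with parameter $2K$ in both replicas. The witness can then be completed through $\cR$ to a path of value at least $y-K^C\sigma_j$. Either the new geodesic meets $\cR$, or the new maximum equals $y$. In both cases a path of excess at most $K^C\sigma_j\le\sigma_{j'}$ meets $\cR$.

By (S1), $\cR$ is covered by at most $3^d$ tiles of generation $j'$. By \eqref{psd}, $\pr(\mathcal A)$ is at most a constant times the expected number of these tiles that are shared. Each of them arises from at most $K^C$ tiles $\tau$. Finally, $N_{j'}\le K^CN_i^*$.
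\end{proof}

Suppose that $\Lambda(\tau)=2k$ is not the least permitted value. Then some $\tau_j$ fails to be $K$-good for $K=k2^{i-j}$. Apply Lemma \ref{key} and Proposition \ref{good}, and sum over $j$ and $k$. We obtain
\begin{equation}\label{tail}
\sum_\tau\pr(\tau\text{ shared},\ \Lambda(\tau)>k)\le Ce^{-k^c}N_i^*(t).
\end{equation}

\subsection{Covariance and overlap in terms of shared tiles}
\begin{lemma}\label{upper}
For $i\ge1$ we have $\Gamma(t)\lesssim\sigma_i^2N_i^*(t)$.
\end{lemma}
\begin{proof}
We have $\Gamma(t)=\Var(\E[Y_n(\omega)\mid g])$. Let $\xi_\tau$ be as in the proof of Proposition \ref{saving}, and $\xi_\tau'$ its analogue for $\omega'$. Apply Efron--Stein to $g$, with the tiles as blocks and $g^*$ as the independent copy. This gives
\[
\Gamma(t)\le\sum_\tau\E\bigl[\E[\xi_\tau\mid g,g^*]^2\bigr]=\sum_\tau\E[\xi_\tau\xi'_\tau].
\]
The product vanishes unless both geodesics meet $\tau$. By regularity and (G2), it is at most $\Lambda(\tau)^C\sigma_i^2$. Apply \eqref{tail}.
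\end{proof}

\begin{lemma}\label{lower}
For every sufficiently small fixed $\eps$, the times $t_i=\eps\sigma_i^2/m_i$ satisfy
\[
N_i(t_i)\le C\,\Ov(t_i)/m_i+\tfrac14N_i^*(t_i)\qquad(i\ge1).
\]
\end{lemma}
\begin{proof}
Put $t=t_i$. By \eqref{tail}, fix $k$ so that the tiles with $\Lambda>k$ contribute at most $N_i^*/8$. Let $K\ge k$.

In a tile $\tau$, choose vertices $u,v$ with the same position, near one third and two thirds of the window. Let $\ell\asymp m_i$ be their time distance. Let $\gamma,\gamma',\gamma_0$ be the best paths from $u$ to $v$ in $\tau^K$ for $\omega,\omega',g$ respectively. Let $\mathcal B_\tau$ be the event that one of the following fails:
\[
\tau\text{ is $K$-good in both replicas},\qquad
\eta(\gamma_0),\,\eta'(\gamma_0)\le K\sqrt\ell,\qquad
|\gamma\cap\gamma_0|,\,|\gamma'\cap\gamma_0|\ge0.9\,\ell .
\]
Outside probability $Ce^{-K^c}$, the three paths are the unrestricted geodesics. Each replica has correlation $e^{-t/2}$ with $g$, and $t\asymp\eps\hat t_\ell$. Theorem \ref{OU}(a) gives $\pr(\mathcal B_\tau)\le Ce^{-K^c}+o_\eps(1)$, uniformly in $i$ and $n$. Choose $K$ large and then $\eps$ small. By Lemma \ref{key} with $j=i$, shared tiles with $\Lambda\le k$ on which $\mathcal B_\tau$ occurs contribute at most $N_i^*/8$.

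It remains to treat $\mathcal E_\tau=\{\tau\text{ shared},\ \Lambda(\tau)\le k\}\setminus\mathcal B_\tau$. On this event, use (G2) to reroute each witness through $u$ and $v$. The vertices involved are joinable because $m_i$ is large. We obtain a path containing $\gamma$ with $\omega$-excess at most $K_1\sigma_i$, where $K_1=5K^{C_0}$. The same holds for $\gamma'$ and $\omega'$.

Add $\delta=10K_1\sigma_i/\ell$ to both $\omega$ and $\omega'$ on $\gamma_0$. Each maximum increases by at least $0.9\,\delta\ell-K_1\sigma_i=0.8\,\delta\ell$. A path gains exactly $\delta$ for each vertex of $\gamma_0$ that it uses. So each new geodesic contains at least $0.8\,\ell$ vertices of $\gamma_0$. The shifted configuration thus lies in the event $\mathcal S_\tau$ that the two geodesics share at least $0.6\,\ell$ vertices in $\tau^K$.

Given $g$, this operation shifts $\eta$ and $\eta'$ by $a\one_{\gamma_0}$, where $a=\delta/\sqrt{1-e^{-t}}$. Our choice of $t$ gives $a^2\ell\lesssim K_1^2/\eps$. By the Cameron--Martin formula,
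\[
\pr(\mathcal S_\tau)\ge e^{-2aK\sqrt\ell-a^2\ell}\,\pr(\mathcal E_\tau)\ge c\,\pr(\mathcal E_\tau).
\]
The sets $\tau^K$ have bounded overlap, so $\sum_\tau\pr(\mathcal S_\tau)\lesssim\Ov(t)/m_i$.
\end{proof}

\subsection{Proof of Theorem \ref{OU}(b)}
By Proposition \ref{saving}, we may fix $r$ so large that $2t_{i-1}\le t_i\le rt_{i-1}$. Take $\eps$ small enough that also $t_i\le1$. Put $\Gamma_i=\Gamma(t_i)$. By \eqref{covf} and the monotonicity of $\Ov$,
\[
t_i\Ov(t_i)\lesssim\Gamma_{i-1}-\Gamma_i .
\]
Let $X_i=\sigma_i^2N_i(t_i)$ for $i\ge1$, $X_i=\sigma_0^2$ for $i\le0$, and $X_i^*=\sum_{l\ge0}2^{-l}X_{i-l}$. Each $N_j$ is non-increasing in $t$, so $\sigma_i^2N_i^*(t_i)\le X_i^*$. Lemmas \ref{upper} and \ref{lower} give
\[
\Gamma_i\le CX_i^*,\qquad X_i\le C(\Gamma_{i-1}-\Gamma_i)+\tfrac14X_i^* .
\]
The first inequality also holds for $i=0$, by \eqref{var}. Since $X_i^*=X_i+\frac12X^*_{i-1}$, the second yields
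\[
X_i^*\le\tfrac23X_{i-1}^*+C_4(\Gamma_{i-1}-\Gamma_i).
\]
Thus $V_i=X_i^*+C_4\Gamma_i$ satisfies $V_i\le V_{i-1}-\frac13X_{i-1}^*\le(1-c)V_{i-1}$. It follows that
\[
\Gamma(t_i)\lesssim(1-c)^i\sigma_0^2\lesssim(t_0/t_i)^{c'}\Var(T_n).
\]
Here $t_0\asymp\hat t_n$, and $t_i\asymp1$ at the last generation in use. Monotonicity of $\Gamma$ gives the bound for $t\ge t_0$. It is trivial for $t<t_0$ and for bounded $n$. \qed

\appendix
\section{Construction of the scales}\label{A}
The appendices use Lemmas \ref{ehr} and \ref{concat}, but no later result. Their notation is independent of the hierarchy of tiles. Let $q=400d$. We choose constants $K$ and $B$ depending only on $d$, and finally a large even integer $L$. Until the last proof of Appendix \ref{B}, constants do not depend on $L$.

Put $m_j=L^j$. Let $u_j$ be the least $u$ such that $\pr(Y_t>u)\le L^{-q}$ for all even $t\le4Dm_j$. Define
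\[
U_0=u_0,\qquad U_j=\max\{u_j,\,BU_{j-1}\}.
\]
For large $L$ we have $U_j\ge B^j\sqrt{q\log L}$. Put $w_0=1$. For $j\ge1$, call $y\ge1$ \emph{cheap} at level $j$ if $h(t,z)\le10U_j$ for some $t\le2m_j$ and some $z$ with $z_1=y$. Let $w_j$ be the least positive integer that is not cheap.

A \emph{box} of level $j$ has duration $m_j$ and radius $w_j$. A \emph{move} of level $j$ has duration in $[Dm_j,2Dm_j]$ and displacement at most $2w_j$.

\begin{proposition}\label{rsw}
For suitable $K,B$ and all large $L$, let $Q$ be a box of level $j$ and $k\ge1$. Each of the following fails with probability at most $L^{-k}$.
\begin{itemize}
\item[(a)] All paths from $Q$ of duration at most $m_j$ have $Y+U_j\osc/w_j\le20kU_j$.
\item[(b)] All moves of level $j$ from $Q$ cost at most $KkU_j$.
\end{itemize}
\end{proposition}
\begin{proof}
Level $0$ involves a bounded number of Gaussians and is immediate. Assume the result at level $j-1$. Write $m,U,w$ for the parameters of level $j$, and $m',U',w'$ for those of level $j-1$. Note that (a) permits the use of Lemma \ref{concat} with $\theta=(\log L)/(40U_j)$ and $b=L$.

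\emph{Preliminaries.} Lemma \ref{concat} at level $j-1$ gives $U\le CLU'$. Applied to the cheap displacement $w-1$, it gives $w\le L^2w'$. By (b), $w>2w'$ when $B\ge K$.

Let $R$ be the largest cost of a move of level $j-1$ starting in the $L$-fold dilation of $Q$. This region is covered by $L^{3d+3}$ boxes of that level. With $B=K(q+3d+3)$ we get
\begin{equation}\label{R}
\pr(R>kU)\le L^{-qk}\qquad(k\ge1).
\end{equation}

Any path from $Q$ of duration at most $m$ and oscillation at most $Lw/2$ can be prolonged, by two such moves, to one of $L^{7d+7}$ fixed pairs of vertices. To see this, round times to multiples of $m'$ and positions to multiples of $w'$, and correct parity by one unit of time. By shifting the second grid by $\pm we_i$, we can preserve a coordinate of the displacement that equals $\pm w$. For paths between two given times, we can instead make both moves last exactly $Dm'$, correcting parity in space.

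By reflection, $\pr(Y(0,v)>U)\le L^{-q/2}$ when $v$ has duration at most $2Dm$. Let $\bar\Phi(g)=L^{-q/2}$. The function $\psi$ of $Y(0,v)$ satisfies $\psi(g)\le U$ and $\psi(0)\le-h(v)$. By convexity,
\begin{equation}\label{half}
\pr\bigl(Y(0,v)>(U-h(v))/2\bigr)\le\bar\Phi(g/2)\le L^{-q/10}.
\end{equation}

\emph{Proof of (a).} Consider paths of duration at most $m$ and oscillation at most $w$. Call one \emph{heavy} if $Y>3U$, or if $Y\ge-2U$ and its displacement has norm $w$. On $\{R\le U\}$, a heavy path from $Q$ prolongs to a fixed pair with $Y>U$, or to one with $h>10U$ and $Y\ge-4U$. By \eqref{R} and \eqref{half}, a heavy path starts in $Q$ with probability at most $L^{-q/20}$.

Truncate the weights from above at $U$, and write $\bar Y$ for the resulting value. Cut a path from $Q$ greedily. A piece ends as soon as its $\bar Y$ exceeds $3U$ or its displacement reaches $w$. A heavy piece, or the last piece, contributes at most $5U$ to $\bar Y+U\osc/w$. Every other piece contributes at most $-U$.

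If the total exceeds $5\lceil k\rceil U$, there are therefore $H\ge\lceil k\rceil$ heavy pieces among at most $6H+6$ pieces. There are at most $C^H$ choices for their starting boxes and for the set of heavy ones. By BK, this has probability at most $\sum_{H\ge k}(CL^{-q/20})^H\le L^{-2k}$.

To undo the truncation, sum $(\omega_v-U)_+$ over the at most $(Cm)^{d+1}$ relevant vertices. Since $\E e^{U(\zeta-U)_+}\le1+e^{-U^2/2}$, this sum exceeds $kU$ with probability at most $2e^{-kU^2}$. This proves (a).

\emph{Mean costs.} We claim that for each $t\in[m/2,m]$, some $v$ of duration $t$ has $h(v)\le K_1U$, where $K_1$ depends only on $d$. Suppose not, and put $t'=t-2Dm'$. Let $Z'$ be the maximum of $Y+U\osc/(2w)$ over paths of duration $t'$ from a given cell at a given time.

Outside probability $L^{-q/20}$, we have $R\le U$, the bound (a) holds with $k=q$, and no fixed pair satisfies the event in \eqref{half}. Put $\rho=40(q+8)$. Paths with $\osc\ge\rho w$ then contribute at most $-160U$ to $Z'$, by (a). The others contribute at most $(5-K_1+\rho)U/2$, which is at most $-160U$ for large $K_1$.

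With $\theta=(\log L)/(40U)$, Cauchy--Schwarz on the exceptional event gives
\[
\E e^{\theta Z'/2}\le L^{-2}+L^{1/2-q/40}\le L^{-1}.
\]
Summing over cells as in Lemma \ref{concat}, we get $\E e^{\theta Y_{Nt'}/2}\le(C/L)^N$ for even $N$. This contradicts $\E Y_n/n\to0$ and proves the claim.

By reflection, $h(t,0)\le2K_1U$ for even $t\in[m,2m]$. Reflecting the other coordinates of a cheap vector gives the displacement $\pm2ye_i$, for any $y<w$, in time at most $4m$ and at mean cost at most $20U$. Use at most four of these per coordinate, then at most $d$ single steps, and fill the remaining time along the axis. This shows that
\begin{equation}\label{mean}
h(t,z)\le CU\qquad\text{for all vertices with }Dm/2\le t\le2Dm,\ |z|\le4w .
\end{equation}

\emph{Proof of (b).} Let $v$ be as in \eqref{mean}. By (a) and Lemma \ref{concat}, $\E Y(0,v)_+\le CU$, so $\psi(0)\ge-CU$. Convexity and $\psi(g)\le U$ give $\psi(-kg)\ge-CkU$. Thus $\pr(Y(0,v)<-CkU)\le L^{-qk/3}$.

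A move of level $j$ from $Q$ can be routed through one of $L^{7d+7}$ fixed pairs of this kind, using two moves of level $j-1$. A union bound and \eqref{R} prove (b). The constant $K$ obtained depends only on $d$, so the induction closes.
\end{proof}

\section{Record scales: proof of Proposition \ref{scales}}\label{B}
Call $j$ a \emph{record} if $U_j=u_j$; thus $0$ is a record. At a record, $\pr(Y_t>U_j/2)>L^{-q}$ for some even $t\le4Dm_j$. The median of $Y_t$ is at most $0$. Convexity therefore gives $\pr(Y_t\ge kU_j/2)\ge L^{-2qk^2}$ for $k\ge1$. Adding at most six moves, we obtain
\begin{equation}\label{plant}
\pr(Y_{6Dm_j}\ge kU_j)\ge L^{-C(k)} .
\end{equation}
We must show that records have bounded gaps. We begin with a deterministic fact.

\begin{lemma}\label{jump}
Let $S:\Z\to[-H,H]$. For $8\le k\le J$, let $M_k^-(i)$ and $M_k^+(i)$ be the maxima of $S$ on $[i-2^k,i-2]$ and $[i+2,i+2^k]$. Call $i$ a \emph{jump} if $|M_k^+(i)-M_k^-(i)|\ge1/2$ for at least half of these $k$. If $J\ge J_0(H)$, at most $2^{(1-c)J}$ points of $[0,2^J)$ are jumps, where $c>0$ is absolute.
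\end{lemma}
\begin{proof}
Call $i$ \emph{steady} at $k$ if $M^\pm_{k+2}(i)-M^\pm_{k-6}(i)<1/8$ for both signs. By monotonicity, each $i$ is steady at all but $O(H)$ scales.

Suppose that $i<i'$ are steady at $k$ and $2^{k-4}\le i'-i\le2^k$. Inclusion of intervals gives
\[
M_k^-(i)<M_{k+2}^-(i')+\tfrac18<M_{k-6}^-(i')+\tfrac14\le M_k^+(i)+\tfrac14 .
\]
A steady point on the left gives the reverse comparison. Consider the steady points with $|M_k^+-M_k^-|\ge1/2$ in a dyadic interval of length $2^k$. They must lie within $2^{k-4}$ of the first or last steady point of that interval. So they occupy at most four of its sixteen equal parts.

Choose $i$ uniformly, and consider the scales in one residue class modulo $4$, in decreasing order. At each of them, $i$ falls in one of these parts with conditional probability at most $1/4$. A jump does so at two fifths or more of the scales of some class. Azuma's inequality concludes the proof.
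\end{proof}

\begin{proposition}\label{records}
There is $A=A(d)$ such that, for large $L$, every record $j$ is followed by a record in $(j,j+A]$.
\end{proposition}
\begin{proof}
Suppose not. Write $U=U_j$ and $t_0=6Dm_j$, so that $U_{j+A}=B^AU$. Below, $c,C$ do not depend on $A$ or $L$.

For even $n\in[Dm_{j+A},2Dm_{j+A}]$ we have $0\le h(n,0)\le CB^AU$. By telescoping, for large $L$ some $n=Nt_0$ in this range satisfies
\begin{equation}\label{incr}
h(n-t_0,0)-h(n,0)\le U .
\end{equation}
Here $N\asymp L^A$. Split $(0,n]$ into $N$ windows of length $t_0$, and choose one of them, $I=(s,s+t_0]$, uniformly. Let $\mathcal O$ consist of $I$ and the weights outside it. Call a window a \emph{shield} if every path disjoint from $\pi$ in that window has excess at least $U$.

\emph{Creating a shield.} The variable
\[
V=\max_z\bigl[Y(0,(s,z))+Y((s+t_0,z),(n,0))\bigr]
\]
is determined by $\mathcal O$ and has the law of $Y_{n-t_0}$. Crossing $I$ at the maximizing position shows that $Y_n-V$ is at least a copy of $Y_{t_0}$ independent of $\mathcal O$. So $\E[Y_n\mid\mathcal O]-V\ge-CU$. By \eqref{incr}, its mean is at most $U$. With probability at least $1/2$, the conditional median of $Y_n$ is therefore at most $V+CU$.

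For such $\mathcal O$, apply \eqref{plant} and Lemma \ref{ehr}(ii). We obtain $y$ with $\pr(Y_n\ge y\mid\mathcal O)\le1/100$, and an event $\mathcal S$ of conditional probability at least $L^{-C}$ on which $Y_n\ge y+U$ and $I$ is a shield.

\emph{Interpolation.} We use F\"ollmer's representation \cite{Leh}. There are a Brownian motion $\mathsf B$, with one coordinate for each relevant vertex of $I$, and an adapted drift $\mathsf u$ such that $\mathsf B_1+\int_0^1\mathsf u$ has the Gaussian law conditioned on $\mathcal S$, and
\[
\E\int_0^1\|\mathsf u\|_2^2=2\log\bigl(1/\pr(\mathcal S\mid\mathcal O)\bigr).
\]
For $\lambda\in[0,2]$, let $\omega_\lambda$ equal $\mathsf B_1+\lambda\int_0^1\mathsf u$ in $I$ and $\omega$ elsewhere.

Let $\mathcal E$ be the event that $\mathcal O$ is as above, $Y_n(\omega_0)<y$, and $\int\|\mathsf u\|_2^2\le C\log L$. For large $C$, $\pr(\mathcal E)\ge2/5$. Stop the drift when it reaches this energy, and apply Girsanov's theorem and Cauchy--Schwarz. For every event $\mathcal A$ and fixed $\lambda$,
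\begin{equation}\label{gir}
\pr\bigl(\mathcal E,\ (I,\omega_\lambda)\in\mathcal A\bigr)\le L^C\,\pr\bigl((I,\omega)\in\mathcal A\bigr)^{1/2}.
\end{equation}

\emph{Three rare events.} Group the windows into blocks of $\lceil\sqrt N\rceil$. Let $S(i)$ be the maximum of $Y(\pi|_{(0,s']})$ over the times $s'$ in block $i$. Extend $S$ by $0$ on the left and by $Y_n$ on the right. Put $\delta=1/(4H)$, where $H=H(A)$ is large. For large $L$, each of the following has probability at most $N^{-c}$ under the original law.
\begin{enumerate}
\item Some initial segment of $\pi$ has $|Y|>HU$.
\item $I$ is a shield, but on one of its sides there is no other shield within $\sqrt N$ windows.
\item Event (1) fails, and the block of $I$ is a jump of $S/(\delta U)$.
\end{enumerate}
For (1), use Proposition \ref{rsw} and Lemma \ref{concat} at level $j+A$. They bound $|Y_n|$ and $\osc(\pi)$, and then bound $Y$ from above on all initial and final segments. Event (2) holds for $O(\sqrt N)$ windows in any configuration. For (3), use Lemma \ref{jump} with $2^J\asymp\sqrt N$.

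Now fix $A$ so large that $L^CN^{-c/2}\to0$ as $L\to\infty$. By \eqref{gir}, there is an outcome in $\mathcal E$ for which none of the three events occurs in $\omega_{1-\delta}$, $\omega_1$ or $\omega_2$, and all geodesics are unique.

\emph{The contradiction.} Let $\gamma$ be the geodesic of $\omega_1$, with value $f$. Its value in $\omega_\lambda$ is affine in $\lambda$, with slope at most $Y_n(\omega_2)-f\le2HU$. So its value in $\omega_{1-\delta}$ is at least $f-U/2$.

A path that avoids $\gamma$ in a shield of $\omega_1$ has value at most $f-U$ for $\lambda=1$. The same holds for $\lambda=0$, since $Y_n(\omega_0)<y\le f-U$. It therefore holds for $\lambda=1-\delta$. Thus the geodesic of $\omega_{1-\delta}$ meets $\gamma$ in the nearby shields on both sides of $I$. By uniqueness, the two geodesics coincide beyond these shields.

By convexity, $Y_n(\omega_{1-\delta})\le f-\delta U$. Let $i$ be the block of $I$. The two functions $S$ agree up to $i-2$, and differ by a constant of at least $\delta U$ from $i+2$ onwards. At each scale $k$, one of them therefore has $|M_k^+(i)-M_k^-(i)|\ge\delta U/2$. So $i$ is a jump of $S/(\delta U)$ for $\omega_1$ or for $\omega_{1-\delta}$. This is the excluded event (3).
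\end{proof}

\begin{proof}[Proof of Proposition \ref{scales}]
Fix $L$; constants may now depend on it. For $m_j\le m<m_{j+1}$, put $\sigma(m)=U_j$ and $w(m)=2w_j$. Properties (S2) and (S3) follow from Proposition \ref{rsw}, by Lemma \ref{concat} and by concatenating boundedly many moves.

For (S4) and large $t$, Proposition \ref{records} gives a record with $t\lesssim m_j\le t/(8D)$. By \eqref{plant} and boundedly many moves, $\pr(Y_t\ge\sigma(t))\ge c$. This is also clear for bounded $t$. By (S2), it remains true for the maximum over paths with $\osc\le K_0w(t)$, if $K_0$ is large. That maximum has median at most $0$, so convexity of its function $\psi$ gives (S4) for every $k$.

We turn to (S1). The lower bound on $\sigma$ follows from $U_{j+1}\ge BU_j$. Let $J>j$ and $\rho=m_J/m_j$. For even $t\le4Dm_J$, Lemma \ref{concat} at level $j$ shows that the function $\psi$ of $Y_t$ satisfies $\psi(\sqrt\rho)\lesssim\rho U_j$. Since $\psi(0)\le0$, convexity gives $u_J\lesssim\sqrt\rho\,U_j$. Passing to the next record gives $U_J\lesssim\sqrt\rho\,U_j$.

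Lemma \ref{concat}, applied to a cheap displacement $w_J-1$, gives $w_J\lesssim\rho w_j$. Finally, for small $c$, a concatenation of at most $cU_J/U_j$ moves of level $j$ has duration at most $2m_J$ and mean cost at most $10U_J$. Together with the monotonicity of $w_j$, this gives $w_J\gtrsim w_jU_J/U_j$.
\end{proof}

\begin{thebibliography}{CGGK93}
\bibitem[AB26]{AB} S. Armstrong and A. Bou-Rabee, \emph{Fluctuation bounds for rotationally invariant first-passage percolation}, arXiv:2610.42124.
\bibitem[ADS23a]{ADS1} D. Ahlberg, M. Deijfen and M. Sfragara, \emph{Chaos, concentration and multiple valleys in first-passage percolation}, arXiv:2302.11367.
\bibitem[ADS23b]{ADS2} D. Ahlberg, M. Deijfen and M. Sfragara, \emph{From stability to chaos in last-passage percolation}, arXiv:2302.11379.
\bibitem[AGH18]{AGH} R. Arratia, S. Garibaldi and A. W. Hales, \emph{The van den Berg--Kesten--Reimer operator and inequality for infinite spaces}, Bernoulli 24 (2018).
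\bibitem[AHT26]{AHT} D. Ahlberg, M. Hillairet and E. Toropova, \emph{Noise sensitivity in last-passage percolation}, arXiv:2601.05361.
\bibitem[Ale97]{Ale} K. S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. 25 (1997).
\bibitem[AR23]{AR} D. Ahlberg and D. de la Riva, \emph{Is `being above the median' a noise sensitive property?}, arXiv:2308.16388.
\bibitem[Bha26]{Bha} M. Bhatia, \emph{A non-trivial dynamics on the directed landscape}, arXiv:2609.35124.
\bibitem[BK85]{BK85} J. van den Berg and H. Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. 22 (1985).
\bibitem[BK93]{BK93} J. van den Berg and H. Kesten, \emph{Inequalities for the time constant in first-passage percolation}, Ann. Appl. Probab. 3 (1993).
\bibitem[BKS99]{BKS} I. Benjamini, G. Kalai and O. Schramm, \emph{Noise sensitivity of Boolean functions and applications to percolation}, Publ. Math. IH\'ES 90 (1999).
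\bibitem[BSS23]{BSS1} R. Basu, V. Sidoravicius and A. Sly, \emph{Rotationally invariant first passage percolation: concentration and scaling relations}, arXiv:2312.14143.
\bibitem[BSS26]{BSS2} R. Basu, V. Sidoravicius and A. Sly, \emph{Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier}, arXiv:2604.01214.
\bibitem[CGGK93]{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten, \emph{Greedy lattice animals I: upper bounds}, Ann. Appl. Probab. 3 (1993).
\bibitem[Cha14]{Cha} S. Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.
\bibitem[Ehr83]{Ehr} A. Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. 53 (1983).
\bibitem[GH20]{GH} S. Ganguly and A. Hammond, \emph{Stability and chaos in dynamical last passage percolation}, arXiv:2010.05837.
\bibitem[GPS10]{GPS} C. Garban, G. Pete and O. Schramm, \emph{The Fourier spectrum of critical percolation}, Acta Math. 205 (2010).
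\bibitem[JRS26]{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{Differentiability of the shape function in the planar corner growth model}, arXiv:2611.33433.
\bibitem[Led94]{Led} M. Ledoux, \emph{Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space}, Bull. Sci. Math. 118 (1994).
\bibitem[Leh13]{Leh} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. H. Poincar\'e Probab. Statist. 49 (2013).
\bibitem[Ngu26]{Ngu} V. Q. Nguyen, \emph{Superconcentration and chaos in Bernoulli percolation}, arXiv:2602.01036.
\bibitem[Ope26]{OAI} OpenAI, \emph{Strict convexity and differentiability of the planar exponential first-passage limit shape}, preprint, github.com/openai/math, 2026.
\bibitem[PV16]{PV} G. Paouris and P. Valettas, \emph{A Gaussian small deviation inequality for convex functions}, arXiv:1611.01723.
\bibitem[TV23]{TV} V. Tassion and H. Vanneuville, \emph{Noise sensitivity of percolation via differential inequalities}, Proc. London Math. Soc. 126 (2023).
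\bibitem[Val17]{Val} P. Valettas, \emph{On the tightness of Gaussian concentration for convex functions}, arXiv:1706.09446.
\end{thebibliography}
\end{document}
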